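\documentclass[letterpaper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{problem}[thm]{Problem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\VV}{\mathcal V}
\newcommand{\Th}{\mathrm{Th}}
\newcommand{\Gal}{\mathrm{Gal}}

\title[A dichotomy for rings of algebraic integers]{A dichotomy for rings of integers of infinite algebraic extensions of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We define $\Z$ in the ring of integers of every field of algebraic numbers whose degree over its maximal totally real subfield is not divisible by all positive integers. For Galois extensions of $\Q$ containing all totally real numbers this condition is also necessary. When it fails, Rumely's local-global principle holds, and the ring of integers is decidable if and only if the field is.
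\end{abstract}
\maketitle

\section{Introduction}

Write $\OO_L$ for the ring of integers of a field $L$ of algebraic numbers. Our subject is the following question.

\begin{problem}\label{problem}
For which infinite algebraic extensions $L$ of $\Q$ is $\Z$ definable in $\OO_L$, and for which is $\Th(\OO_L)$ decidable?
\end{problem}

Both behaviours occur. J. Robinson \cite{Ro} defined $\Z$ in the ring of integers of the field $T$ of all totally real numbers, and she conjectured that the ring of integers of any totally real field is undecidable. On the other side, R. Rumely \cite{Ru1} proved a local-global principle for the ring of all algebraic integers, and L. van den Dries \cite{vdD} deduced that this ring is decidable. M. Jarden and A. Razon \cite{JR} extended the principle to the fixed fields of almost all finite tuples of automorphisms.

The question also governs the corresponding one for fields, because the usual way to show that $L$ is undecidable is to define $\OO_L$ in it. This is how C. Mart\'inez-Ranero, J. Utreras and C. Videla \cite{MUV} treated the compositum $\Q^{(2)}$ of all quadratic fields. They used the fact that the units of a CM field are real up to roots of unity, and they conjectured that the compositum $K^{(d)}$ of the extensions of degree at most $d$ of a number field $K$ is always undecidable.

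Call an algebraic extension \emph{big} if every positive integer divides the degree of one of its finite subextensions. B. Mazur, K. Rubin and A. Shlapentokh \cite{MRS1} defined $\Z$ in $\OO_L$ whenever $L/\Q$ is not big, which settled that conjecture. C. Springer \cite{Sp1,Sp2} treated many big subfields of $T(i)$, including $T(i)$ and $\Q^{\rm ab}$, and recently all abelian extensions of $\Q$ were covered in \cite{MRS2}. We show that one condition accounts for all these results, and that it is the exact boundary for Galois fields containing $T$. Put $L^+=L\cap T$.

\begin{mainthm}
Let $L$ be an algebraic extension of $\Q$.
\begin{enumerate}
\item[(a)] If $L/L^+$ is not big, then $\Z$ is definable in $\OO_L$, by a formula without parameters that does not depend on $L$. Hence $\Th(\OO_L)$ is undecidable.
\item[(b)] Suppose that $L$ is Galois over $\Q$, that $T\subset L$, and that $L/T$ is big. Then $L$ satisfies Rumely's local-global principle, $\Z$ is not definable in $\OO_L$ even with parameters, and $\Th(\OO_L)$ is Turing equivalent to $\Th(L)$. The same is true of every algebraic extension of $L$.
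\end{enumerate}
\end{mainthm}

So for an arbitrary Galois extension $L$ of $\Q$, the ring $\Z$ is definable in $\OO_{LF}$ for all totally real $F$ if and only if $L/L^+$ is not big. Here are some concrete cases.

\begin{cor}\label{examples}
\begin{enumerate}
\item[(i)] The ring $\Z$ is definable in the ring of integers of the maximal pronilpotent extension $\Q^{\rm nil}$ of $\Q$, of any finite extension of a subfield of $T(i)$, and of any compositum of a totally real field with a field $K^{(d)}$.
\item[(ii)] The ring of integers of $L_\infty=T(i,\sqrt[n]{2}\colon n\ge1)$ is decidable, while that of every field $L$ with $T(i)\subset L\subsetneq L_\infty$ is undecidable.
\end{enumerate}
\end{cor}

Part (a) combines the ring introduced in \cite{MRS1} with a $p$-adic form of the observation on units used in \cite{MUV}. Most of the work goes into the local-global principle of part (b). There we produce totally real integral points on an auxiliary variety, built so that each of its divisors at infinity has many real points. The construction requires a finite configuration of complex conjugations, which we obtain from Glauberman's $Z^*$-theorem. The passage from the local-global principle to decidability follows ideas of \cite{vdD} and of L. Darni\`ere \cite{Da}; we include a proof of the form we need.

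For background on definitions of $\OO_L$ in $L$ see \cite{Sh}, and for an overview of the area see \cite{Ko}.

\section{Undecidability}

We begin with some notation. All fields of algebraic numbers lie in a fixed algebraic closure $\Qb$, and $G_F$ is the absolute Galois group of $F$. A \emph{conjugation} is an element of order two of $G_\Q$, that is, complex conjugation for some embedding of $\Qb$ in $\mathbb C$. The letter $c$ is reserved for conjugations. They form a compact conjugacy class and topologically generate $G_T$. Since $T/\Q$ is Galois, $[L:L^+]=[LT:T]$ as supernatural numbers.

The ring $A=\OO_L[X]/(X^4+1)$ is interpretable in $\OO_L$, uniformly in $L$. Hence
$$R=\{x\in\OO_L\colon \forall\varepsilon\in A^\times\ \exists\delta\in A^\times\ \ \delta\equiv1+x(\varepsilon-1)\bmod(\varepsilon-1)^2A\}$$
is uniformly definable. This construction is from \cite{MRS1}, and it was applied to auxiliary rings such as $A$ in \cite{Sp2}. As shown there, $R$ is a ring. Indeed, $\varepsilon^{\pm1}$ are witnesses for $\pm1$, and a product of witnesses is a witness for the sum. If $\delta$ is a witness for $(x,\varepsilon)$, then a witness for $(y,\delta)$ is one for $(xy,\varepsilon)$.

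\begin{lemma}\label{real}
If $L/L^+$ is not big, then $R\subset T$.
\end{lemma}
\begin{proof}
Let $x\in R$ and let $\zeta$ be a primitive eighth root of unity. Some prime $p$ has finite exponent in $[L(\zeta)T:T]$. So there is a number field $k\subset L$ containing $x$ such that, with $K=k(\zeta)$, every finite extension of $KT$ inside $L(\zeta)T$ has degree prime to $p$. Let $J$ be the set of restrictions to $K$ of elements of $G_T$, and put $\chi(j)=j(i)/i$ for $j\in J$.

Take $\varepsilon\in\OO_K^\times$. After replacing it by a power, we may assume that $\varepsilon\equiv1\bmod p^2$ and that $\varepsilon$ is the image of a unit of $A$ under $X\mapsto\zeta$. The latter is possible because $\OO_k[X]/(X^4+1)$ is an order in a product of fields, one of which is $K$. For $y\in R\cap k$ and $n\in\N$, the definition of $R$, applied to $\varepsilon^{p^n}$, gives a unit $\delta$ of $\OO_{L(\zeta)}$ with
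$$\delta\equiv1+y(\varepsilon^{p^n}-1)\bmod p^{2n+4}.$$
The degree $d=[KT(\delta):KT]$ is prime to $p$. Let $\eta_{1}$ be the norm of $\delta$ from $KT(\delta)$ to $T(i)$, and let $\eta_{-1}$ be its image under the nontrivial automorphism of $T(i)/T$. As $\varepsilon^{p^n}\equiv 1\bmod p^{n+2}$, we have
$$\eta_{\pm1}\equiv1+d\sum_{\chi(j)=\pm1}j(y)\,(j(\varepsilon)^{p^n}-1)\bmod p^{2n+4}.$$
The unit $\eta_1/\eta_{-1}$ has absolute value $1$ in every complex embedding, so it is a root of unity. It is congruent to $1$ modulo $p^2$, so it equals $1$. Embed $\Qb$ in $\mathbb C_p$, subtract the two congruences, divide by $p^n$ and let $n\to\infty$. The result is
$$\sum_{j\in J}\chi(j)\,j(y)\log_p j(\varepsilon)=0 .$$
This holds for all powers $y$ of $x$. By Vandermonde's determinant, the sum of $\chi(j)\log_pj(\varepsilon)$ over $B=\{j\in J\colon j(x)=x\}$ vanishes. The logarithm is injective on elements congruent to $1$ modulo $p^2$, and therefore $\prod_{j\in B}j(\varepsilon)^{\chi(j)}=1$.

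Let $\psi$ be the function on all embeddings of $K$ in $\Qb$ which equals $\chi$ on $B$ and $0$ elsewhere. Fix $c$ and an archimedean absolute value on $\Qb$ invariant under $c$. We have shown that $\sum_j\psi(j)\log|j(\varepsilon)|=0$ for every $\varepsilon\in\OO_K^\times$. By Dirichlet's unit theorem, $\psi(j)+\psi(cj)$ does not depend on $j$. Its value is $0$, as one sees from an embedding that moves $\sqrt2$. Since $\psi(\mathrm{id})=1$, we get $c|_K\in B$, that is, $c(x)=x$. This holds for every $c$.
\end{proof}

The next step is elementary. It joins J. Robinson's inductive definition \cite{Ro} to a comparison of size and divisibility of the kind used by J. Denef \cite{De}.

\begin{lemma}\label{defZ}
One formula without parameters defines $\Z$ in every subring $R$ of $\OO_T$.
\end{lemma}
\begin{proof}
Write $y\succeq0$ if $y_0^2y=y_1^2+\dots+y_4^2$ for some $y_0,\dots,y_4\in R$ with $y_0\ne0$. This holds for $y\in\N$, and it implies that $y$ is totally nonnegative. Put
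$$S(n,m,a)=\{y\in R\colon y\succeq0,\ n-y\succeq0,\ m-y\text{ divides }a\}.$$
Let $n\in\N$ and $f(Y)=Y(Y-1)\cdots(Y-n)$, and take an integer $m>n+n^{n+1}$. We claim that $S(n,m,f(m))=\{0,\dots,n\}$. One inclusion is clear. If $y$ lies in the set, then $m-y$ divides $f(y)$, and all conjugates of the algebraic integer $f(y)/(m-y)$ have absolute value less than $1$. Hence $f(y)=0$.

Now $x\in\N$ if and only if some set $S=S(n,m,a)$, with $n,m,a\in R$, contains $0$ and contains $y+1$ for every $y\in S\setminus\{x\}$. Indeed, for $x\notin\N$ such a set would contain $\N$, contrary to the condition $n-y\succeq0$.
\end{proof}

\section{A local-global principle}

Varieties are quasi-projective and geometrically irreducible, and we identify them with their sets of $\Qb$-points. The letter $w$ denotes a nontrivial valuation of $\Qb$. ``Almost all $w$'' means all except those above finitely many rational primes.

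Let $V$ be a variety over $L$. A \emph{Skolem datum} on $V$ over $L$ is a family of nonempty $w$-adically open sets $\Omega_w\subset V$ with two properties.
\begin{itemize}
\item For some number field $k\subset L$ over which $V$ is defined, $\sigma\Omega_w=\Omega_{\sigma w}$ for all $\sigma\in G_k$.
\item There is a finite set $\Phi$ of regular functions on $V$, with coefficients in $\Qb$, such that for almost all $w$ the set $\Omega_w$ contains every point at which $\Phi$ takes $w$-integral values. We say that $\Phi$ \emph{controls} the datum.
\end{itemize}
A \emph{solution} is a point of $\bigcap_w\Omega_w$. Each $\Omega_w$ is Zariski dense, so a datum restricts to any nonempty open subvariety. We say that $L$ satisfies \emph{Rumely's local-global principle} if every Skolem datum over $L$ has a solution in $V(L)$. In particular, an affine variety over $L$ then has a point with coordinates in $\OO_L$ as soon as it has one with coordinates in $\OO_{\Qb}$. Our constructions over $T$ involve only finitely many algebraic numbers, so they always descend to a totally real number field.

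We use two theorems of Rumely. The first is in \cite{Ru1}; see also \cite{MB}. The second is a case of the main theorem of \cite{Ru2}.

\begin{thm}\label{rumely}
Every Skolem datum has a solution in $V(\Qb)$.
\end{thm}

\begin{thm}\label{FS}
Let $C$ be a smooth projective curve over a totally real number field $k$, and let $\mathfrak X\subset C$ be finite, nonempty and $G_k$-stable. For each place $v$ of $k$ let $E_v\subset C(\mathbb C_v)$ be a nonempty Galois-stable set bounded away from $\mathfrak X$. Suppose that $E_v$ is a finite union of compact segments of $C(k_v)$ for real $v$, is the set of points whose reduction avoids that of $\mathfrak X$ for almost all finite $v$, and is a finite union of closed balls for the remaining $v$. If the global Green's matrix of $(E_v)_v$ relative to $\mathfrak X$ is negative definite, then infinitely many points of $C$ have all their $k$-conjugates in $E_v$ for every $v$.
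\end{thm}

The Green's matrix is indexed by $\mathfrak X$. It is a sum of local matrices over the places of $k(\mathfrak X)$, with positive weights. These have Robin constants on the diagonal and nonnegative values of Green's functions off it. No entry increases when the sets $E_v$ are enlarged.

\begin{lemma}\label{bertini}
Let $Y$ be a normal projective variety of positive dimension over a totally real number field $k$. Let $V\subset Y$ be smooth and open, and let $Z\subset V$ be finite and $G_k$-stable. Let $D_1,\dots,D_l$ be $k$-irreducible divisors disjoint from $V$. Suppose that each $D_\nu$ has, at some real place of $k$, a real point at which $D_\nu$ and $Y$ are smooth. Then there is a smooth projective curve $C\subset Y$ over $k$ containing $Z$ such that each $C\cap D_\nu$ is one closed point, whose residue field has a real place.
\end{lemma}
\begin{proof}
We may assume that $m=\dim Y\ge2$ and that the given real points are distinct. Consider the affine space of $(m-1)$-tuples $F$ of forms of a fixed large degree vanishing on $Z$. By Bertini's theorem, a general $F$ cuts out a smooth geometrically irreducible curve $C$ through $Z$.

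The pairs $(y,F)$ with $y\in D_\nu$ and $F(y)=0$ form a vector bundle over $D_\nu$. It is irreducible over $k$ and generically finite over the space of tuples. So for $F$ in a Hilbert set, every $C\cap D_\nu$ is a single closed point. At each real place there is a real tuple whose zero set meets the relevant $D_\nu$ transversally at the given real points. The zero sets of nearby real tuples still meet these $D_\nu$ in real points. Finally, Hilbert sets are dense in the product of the real completions.
\end{proof}

\begin{lemma}\label{poles}
Let $Y$ be a normal projective variety over $T$, and let $V\subset Y$ be smooth and open. Let $\Omega$ be a Skolem datum on $V$ over $T$, controlled by $\Phi$. Suppose that
\begin{enumerate}
\item every conjugation fixes a point of $V$;
\item for each prime divisor $D$ of $Y_{\Qb}$ along which a member of $\Phi$ has a pole, the fixed points of some conjugation are Zariski dense in $D$.
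\end{enumerate}
Then $\Omega$ has a solution in $V(T)$.
\end{lemma}
\begin{proof}
We may assume $\dim Y>0$. Work over a totally real number field $k$, and let $P$ be a solution given by Theorem \ref{rumely}. Let $Z\subset V$ be a finite $G_k$-stable set that contains $P$ and, by (1), a real point for each real place of $k$. By (2), Lemma \ref{bertini} applies to the $k$-irreducible divisors containing the poles of $\Phi$. Let $C$ be the resulting curve and $\mathfrak X$ its intersection with these divisors. If there are no poles, let $\mathfrak X$ be the Galois orbit of a real point of $C$ not conjugate to $P$.

The functions in $\Phi$ are regular on $C\setminus\mathfrak X$. So for almost all $w$, a point of $C\cap V$ whose reduction avoids that of $\mathfrak X$ lies in $\Omega_w$. This determines $E_v$ for almost all finite $v$. At the remaining finite places, let $E_v$ be the union of the conjugates of a ball about $P$, small enough that its algebraic points lie in $\Omega_w$ for the valuation $w$ induced by $\Qb\subset\mathbb C_v$. At each real place start with any segment of $C(k_v)$ away from $\mathfrak X$.

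Every $x\in\mathfrak X$ is a real point at some archimedean place of $k(\mathfrak X)$. With $t$ a real local parameter at $x$, add the segment $\delta\le t\le2\delta$ to the corresponding $E_v$. The Robin constant at $x$ for that place is then at most $\log\delta+O(1)$. This follows from the maximum principle on a fixed disc about $x$, by comparison with the same segment in $\mathbb P^1$. As $\delta\to0$, all diagonal entries of the Green's matrix tend to $-\infty$ and the other entries stay bounded. So the matrix becomes negative definite, and Theorem \ref{FS} gives infinitely many totally real points of $C$. Those lying in $V$ are solutions.
\end{proof}

Bigness first enters through the following capitulation statement. Related results for abelian extensions are in \cite{Bo,Ja}.

\begin{lemma}\label{ray}
Let $L/T$ be big, with no real embedding. Let $\mathfrak a$ be a fractional ideal of a number field $k\subset L$, prime to an integer $m\ge1$. Then $\mathfrak a\OO_L$ has a generator $u\equiv1\bmod m$.
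\end{lemma}
\begin{proof}
Enlarge $k$ so that it has no real embedding, and contains $i$ if $L$ does. Put $K_1=kT$. By bigness there is a finite extension $K\subset L$ of $K_1$ whose degree $n$ is a multiple of the order of $\mathfrak a$ in the ray class group modulo $m$. Thus $\mathfrak a^n=(\omega)$ with $\omega\in k$ and $\omega\equiv1\bmod m$. Algebraic extensions of $T$ without real embeddings are pseudo algebraically closed (PAC) \cite{MB,Po}, so $\omega=N_{K/K_1}(u_0)$ for some $u_0\in K$.

Let $J$ and $J_1$ be the sets of $T$-embeddings of $K$ and $K_1$ in $\Qb$. Let $E$ be the set of all pairs $\{j,cj\}$, where $j\in J$ and $c$ is a conjugation. Consider the homomorphism
$$\nu\colon(\Qb^\times)^E\to(\Qb^\times)^J,\qquad \nu(y)_j=\prod_{\epsilon\ni j}y_\epsilon .$$
We claim that its image contains every vector whose product over each fibre of $J\to J_1$ is $1$. A character $(n_j)$ which is trivial on the image satisfies $n_{cj}=-n_j$ for all $c$ and $j$. Hence $n_{\sigma j}=(\sigma(i)/i)\,n_j$ for all $\sigma\in G_T$. If the character is nontrivial, this forces $i\in K$, so $i\in K_1$, and $n_j$ is constant on the fibres. The claim follows.

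Let $Y$ be the projective space with coordinates $y_\epsilon,z_\epsilon$ ($\epsilon\in E$), with the $T$-structure for which $G_T$ permutes the coordinates as it permutes $E$. Let $V$ be the complement of the coordinate hyperplanes, and put $u_j=j(u_0)\,\nu(y/z)_j$. Define $\Omega_w$ by requiring, for all $j$, that $w(u_j)=w(j\mathfrak a)$, and also that $w(u_j-1)\ge w(m)$ if $w(m)>0$.

These sets are nonempty. In the fibre over $j_1\in J_1$, choose values satisfying the conditions for all the $u_j$ but one, and choose the last so that the product is $j_1(\omega)$. The last value also satisfies the conditions, and by the claim all these values are attained at one point of $V$.

We have a Skolem datum over $T$ controlled by the functions $u_j^{\pm1}$. Their poles are coordinate hyperplanes. The two hyperplanes indexed by $\{j,cj\}$ are stable under $c$, so their $c$-fixed points are dense. Lemma \ref{poles} gives a solution in $V(T)$. The value of $u_{\rm id}$ there lies in $K$ and is the required generator.
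\end{proof}

Now let $X$ be a smooth projective curve of genus $g$ over $T$. Let $\partial\subset X$ be a $G_T$-stable set of $r\ge2$ points, and put $V=X\setminus\partial$ and $n_0=2g+r+3$. Given $Q\in V(T)$, let $H_n$ be the space of sections of $\OO(nQ)$ over $\Qb$. We view them as rational functions, but their zeros are always counted as zeros of sections. The restriction map $H_{n_0}\to\Qb^{\,\partial}$ is onto. We fix a linear right inverse $\rho$, defined over $T$, with $\rho(1)=1$. The next lemma adapts a step of L. Moret-Bailly's proof of Theorem \ref{rumely} in \cite{MB}.

\begin{lemma}\label{boundary}
Let $L/T$ be big, with no real embedding. Suppose that every conjugation fixes a point of $V$, and let $\Omega$ be a Skolem datum on $V$ over $T$. Then there are $Q\in V(T)$ and a $G_L$-equivariant function $e\colon\partial\to\Qb^\times$ with the following property. For all $n\ge n_0$ and all $w$, some $f\in H_n$ with $f|_\partial=e^n$ has all its zeros in $\Omega_w$.
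\end{lemma}
\begin{proof}
Work over a totally real number field $k$. Choose a nonempty finite set $S$ of primes outside which $X$ has a smooth projective model, the closure $\bar\partial$ of $\partial$ is \'etale, and $\Omega_w$ contains every point whose reduction avoids $\bar\partial$. Apply Lemma \ref{poles}, with $\Phi=\emptyset$, to the conditions above $S$ alone. We get $Q\in V(T)$ lying in $\Omega_w$ for all $w$ above $S$. Enlarge $k$ so that $Q$ and $\rho$ are defined over it.

The section $1\in H_{n_0}$ vanishes only at $Q$. By continuity of zeros there is an integer $m$, whose prime factors are the primes of $S$, with this property: for $w$ above $S$ and $h\in\Qb^{\,\partial}$ congruent to $1$ modulo $m$ at $w$, the zeros of $\rho(h)$ lie in $\Omega_w$. One $m$ suffices because these $w$ form finitely many $G_k$-orbits. Regarding $\rho(h)$ as a member of $H_n$ only adds zeros at $Q$.

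The restriction of $\OO(Q)$ to $\bar\partial$ is a fractional ideal $\mathfrak a$, away from $S$, of the \'etale algebra $k[\partial]$. Apply Lemma \ref{ray} to each factor of $L[\partial]$. This gives $e\in L[\partial]^\times$ which generates $\mathfrak a$ away from $S$ and is congruent to $1$ modulo $m$.

For $w$ above $S$ take $f=\rho(e^n)$. For the other $w$, the element $e^n$ generates $\OO(nQ)|_{\bar\partial}$ over the valuation ring of $w$. Since $n-r>2g-2$, it lifts to a section $f$ of $\OO(nQ)$ on the model over that ring. The zeros of $f$ do not meet $\bar\partial$, so they lie in $\Omega_w$.
\end{proof}

The hypothesis that $L$ is Galois will be used through a lemma on groups.

\begin{lemma}\label{group}
Let $\Gamma$ be a profinite group whose order is divisible by infinitely many primes. Suppose that $\Gamma$ is topologically generated by a closed, conjugation-invariant set $\CC$ of involutions. Let $N$ be an open normal subgroup and let $n_0\ge1$. Then there are $x\in\CC$ and open subgroups $H\trianglelefteq H'\le N$ with $[H':H]\ge n_0$ such that every coset of $H$ in $H'$ contains an element $h$ with $xh\in\CC$.
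\end{lemma}
\begin{proof}
For $x,y\in\CC$, every element $x(xy)^t$ is conjugate in $\langle x,y\rangle$ to $x$ or to $y$, and so belongs to $\CC$.

Suppose first that the orders of the products $xy$ have no finite bound. Choose $x,y$ so that $h=(xy)^{[\Gamma:N]}$ has order at least $n_0$ modulo some open normal subgroup $H\le N$. Then $H'=\langle h\rangle H$ works.

Suppose next that $\CC$ has an infinite subset of commuting elements. Infinitely many of them lie in one coset of $N$; call these $x,x_1,x_2,\dots$. Take $d$ with $2^d\ge n_0$. The elements $xx_\nu$ generate an infinite elementary abelian $2$-group. So we can choose $2^d$ of them which are linearly independent modulo some open normal $N_1\le N$. Let $H'$ be generated by these and $N_1$. Let $H$ be the kernel of a homomorphism $H'\to H'/N_1\to\mathbb F_2^d$ that sends the chosen elements onto all of $\mathbb F_2^d$. This also works.

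It remains to rule out the case in which all products $xy$ have order at most some integer $b$ and $\CC$ has no infinite commuting subset. We use the following observation.
\begin{itemize}
\item[$(*)$] If $xy$ has even order $2t$, then $x'=x(xy)^t\in\CC$ commutes with $x$, differs from $x$, and is congruent to $x$ modulo any normal subgroup containing $xy$.
\end{itemize}

\emph{Step 1.} Let $P$ be a Sylow pro-$2$ subgroup of $\Gamma$. We show that $\CC\cap P$ is finite. For a finite commuting set $A\subset\CC\cap P$, let $\mathcal D_A$ be the compact set of elements of $\CC\cap P$ that commute with $A$. Inside $P$, products of distinct involutions of $\CC$ have even order. So by $(*)$, an accumulation point $x$ of $\mathcal D_A$ is also one of $\mathcal D_{A\cup\{x\}}$.

If $\CC\cap P$ is infinite, it follows that there is a set $A$ such that some $a\in A$ is an accumulation point of $\mathcal D_A$. Given such a set, pick $x\in\mathcal D_A\setminus A$. If $x$ is an accumulation point of $\mathcal D_A$, then $A\cup\{x\}$ has the same property. Suppose that $x$ is isolated. For $y\in\mathcal D_A$ near $a$, the element $yxy\in\mathcal D_A$ is near $axa=x$, and hence equals $x$. So $a$ is an accumulation point of $\mathcal D_{A\cup\{x\}}$, and again $A\cup\{x\}$ has the property. Repeating this produces an infinite commuting set, a contradiction.

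\emph{Step 2.} Choose an open normal subgroup $N_2$ containing no product of two distinct elements of $\CC\cap P$. Any two commuting involutions can be conjugated simultaneously into $P$. So by $(*)$, $xy$ has odd order whenever $x,y\in\CC$ and $xy\in N_2$.

Let $G$ be a finite quotient of $\Gamma$ whose order is divisible by a prime $p>\max(2,b,[\Gamma:N_2])$. Let $\bar N$ be the image of $N_2$, and let $O$ be the largest normal subgroup of odd order of $\bar N$. For $x$ in the image of $\CC$, the product of $x$ with any of its conjugates in $\bar N\langle x\rangle$ has odd order. The $Z^*$-theorem \cite{Gl} says that such an $x$ is central in $\bar N\langle x\rangle$ modulo the largest normal subgroup of odd order, which here is $O$. Hence $\bar N/O$ is central in $G/O$.

Take a chief series of $G$ through $O$ and $\bar N$, and let $U/U'$ be its highest factor of order divisible by $p$. Then $U\le\bar N$. We claim that $U/U'$ is central. If it lies above $O$, this was just shown. If it lies in $O$, it is an elementary abelian $p$-group, by the Feit--Thompson theorem \cite{FT}. If some $x$ from $\CC$ moved the class of $u\in U$, then the product of $x$ and $u^{-1}xu$ would have order divisible by $p>b$, which is impossible. This proves the claim.

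So $U/U'$ is a central Sylow $p$-subgroup of $G/U'$. By the Schur--Zassenhaus theorem it is a direct factor. But a group generated by involutions has no nontrivial quotient of odd order.
\end{proof}

Let $T\subset K'\subset K$ be finite extensions, with $K'$ having no real embedding. Let $I$ and $J$ be the sets of $T$-embeddings of $K'$ and $K$ in $\Qb$, and let $J_s$ be the fibre of $J$ over $s\in I$. For $s,t\in I$ and a permutation $\tau$ of $\partial$, call $(\tau,\{s,t\})$ \emph{complete} if for all $j\in J_s$ and $l\in J_t$ there is a conjugation that induces $\tau$ on $\partial$ and maps $j$ to $l$. This is symmetric in $s$ and $t$. It forces $s\ne t$, because conjugations act on $I$ without fixed points.

\begin{lemma}\label{complete}
Let $L/T$ be big and Galois, and let $K_1\subset L$ be a finite extension of $T$ with no real embedding. Then there are finite extensions $K_1\subset K'\subset K\subset L$ with $[K:K']\ge n_0$ for which a complete pair exists.
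\end{lemma}
\begin{proof}
Let $M/T$ be a finite Galois extension containing $K_1$ over which the points of $\partial$ are rational. Apply Lemma \ref{group} to $\Gamma=\Gal(LM/T)$ and $N=\Gal(LM/M)$, with $\CC$ the image of the conjugations. The normal subgroup $U=\Gal(LM/L)$ meets $N$ trivially. Let $K$ and $K'$ be the fixed fields of $HU$ and $H'U$. They lie between $K_1$ and $L$, and $[K:K']=[H':H]$.

Let $s$ be the inclusion of $K'$, let $t=xs$, and let $\tau$ be induced by $x$. The members of $J_s$ and $J_t$ are the restrictions of the elements $h_1$ and $xh_2$, with $h_1,h_2\in H'$. Choose $h\in h_2h_1^{-1}H$ with $xh\in\CC$. Then $xh\cdot h_1\in xh_2H$, and $xh$ induces $\tau$ because $h\in N$.
\end{proof}

We also need a standard monodromy computation.

\begin{lemma}\label{monodromy}
Let $\partial'$ be a nonempty set of $r'$ points of $X$, and let $\mathcal N$ be a line bundle of degree $n\ge2g+r'+3$. Let $\mathbb A$ be the affine space of sections of $\mathcal N$ with prescribed nonzero values on $\partial'$. Then a general member of $\mathbb A$ has $n$ distinct zeros, and the members with distinct zeros, together with a numbering of the zeros, form an irreducible variety.
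\end{lemma}
\begin{proof}
By Riemann--Roch, vanishing on an effective divisor of degree $d\le4$ disjoint from $\partial'$ defines an affine subspace of codimension $d$. So the members with a multiple zero form a hypersurface, and those with a triple zero or two double zeros have codimension at least two. Hence some member has exactly one double zero and its other zeros simple. The pairs $(f,x)$ with $f(x)=0$ form a smooth variety, so the local monodromy at that member is a transposition. The triples $(f,x,x')$ with $x\ne x'$ zeros of $f$ form an irreducible variety, so the monodromy group is doubly transitive. It is therefore the full symmetric group.
\end{proof}

\begin{thm}\label{LGP}
Let $L/T$ be a big Galois extension with no real embedding. Then every algebraic extension $L'$ of $L$ satisfies Rumely's local-global principle.
\end{thm}
\begin{proof}
\emph{Step 1: reduction to a curve over $T$.} Take a Skolem datum over $L'$ on a variety $V_0$. We may assume that $V_0$ is smooth, affine and of positive dimension. Everything is defined over a finite extension $K_0\subset L'$ of $T$ with no real embedding. The Weil restriction $V_1$ of $V_0$ from $K_0$ to $T$ is geometrically the product of the conjugates of $V_0$. The product of the conjugate data is a Skolem datum on $V_1$ over $T$, and a solution in $V_1(L)$ projects to a solution in $V_0(L')$. Every conjugation permutes the factors freely, so it fixes a point of $V_1$.

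Descend to a totally real number field. By Theorem \ref{rumely} and Lemma \ref{bertini}, applied to a normal compactification with no divisors prescribed, there is a smooth curve in $V_1$ that contains a solution over $\Qb$ and a real point for each real place. The datum restricts to this curve. So it suffices to find a solution in $V(L)$ for a datum $\Omega$ as in Lemma \ref{boundary}. Let $\Phi$ control $\Omega$.

\emph{Step 2: an auxiliary variety.} Take $Q$ and $e$ from Lemma \ref{boundary}. Let $K_1\subset L$ be a finite extension of $T$, with no real embedding, such that $e$ is $G_{K_1}$-equivariant. Take $K'\subset K$ from Lemma \ref{complete}, and put $n=[K:K']$. Each $s\in I$ gives a conjugate $e_s\colon\partial\to\Qb^\times$ of $e$. Since $Q$ and $\Omega$ are defined over $T$, each $e_s$ has the property stated in Lemma \ref{boundary}.

Define the set of \emph{edges}
$$E=\bigl\{(\tau,\{(s,a),(t,\tau a)\})\colon(\tau,\{s,t\})\text{ is complete},\ a\in\partial\bigr\}.$$
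The group $G_T$ acts on $E$, by conjugation on $\tau$. The number $q$ of edges containing $(s,a)$ is the number of complete pairs containing $s$. It is positive and independent of $(s,a)$, because $G_T$ is transitive on $I$.

Let $H^\circ\subset H_n$ be the space of sections vanishing on $\partial$. Let $Y_0$ be the projective space with coordinates $\lambda$, $z_\epsilon$ ($\epsilon\in E$) and $\eta_s\in H^\circ$ ($s\in I$). The natural semilinear action of $G_T$ gives it a $T$-structure. For $s\in I$ put
$$f_s=\rho\Bigl(\bigl(e_s(a)^n\prod_{\epsilon\ni(s,a)}z_\epsilon\bigr)_{a\in\partial}\Bigr)+\lambda^{q-1}\eta_s\ \in H_n .$$
This is homogeneous of degree $q$ in the coordinates, and
\begin{equation}\label{values}
f_s(a)=e_s(a)^n\prod_{\epsilon\ni(s,a)}z_\epsilon\qquad(a\in\partial).
\end{equation}
Let $Y_0'\subset Y_0$ be the open set where $\lambda\ne0$ and every $f_s$ has $n$ distinct zeros. Let $W'\subset Y_0'\times X^J$ consist of the points $(y,(x_j))$ such that, for every $s$, the family $(x_j)_{j\in J_s}$ is a numbering of the zeros of $f_s$. It is finite \'etale over $Y_0'$ and defined over $T$. Let $W\subset W'$ be the dense open set where no $z_\epsilon$ vanishes.

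The map from $W$ to the torus with coordinates $z_\epsilon/\lambda$ is smooth. Its fibres are products of the irreducible varieties of Lemma \ref{monodromy}. Hence $W$ is geometrically irreducible. Let $Y$ be the normalization of $Y_0$ in the function field of $W$. Then $W'$ is the preimage of $Y_0'$ in $Y$.

By \eqref{values}, each $x_j$ maps $W$ into $V$. Let $\Omega_w'\subset W$ be the set where all $x_j$ lie in $\Omega_w$. It is nonempty: put $\lambda=z_\epsilon=1$, choose the $f_s$ by Lemma \ref{boundary}, and perturb the $\eta_s$ to make the zeros distinct. So $\Omega'$ is a Skolem datum on $W$ over $T$, controlled by the functions $\phi(x_j)$ with $\phi\in\Phi$. At a point of $W(T)$ we have $\sigma x_j=x_{\sigma j}$ for all $\sigma\in G_T$, so $x_{\rm id}\in V(K)\subset V(L)$. It now suffices to check the two hypotheses of Lemma \ref{poles} for $\Omega'$.

\emph{Step 3: real points.} Let $c$ be a conjugation and $y$ a $c$-fixed point of $Y_0'$. Then $c$ carries the zeros of $f_s$ to those of $f_{cs}$, and it acts freely on $I$. Number the zeros arbitrarily for one member of each pair $\{s,cs\}$, and put $x_{cj}=c(x_j)$ for the other. This gives a $c$-fixed point of $W'$ above $y$. The $c$-fixed points are dense in $Y_0$, so hypothesis (1) holds.

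Let $D$ be a prime divisor of $Y_{\Qb}$ along which some $\phi(x_j)$ has a pole. Then $x_j$ is constant on $D$, with value in $\partial$. By \eqref{values}, the image of $D$ in $Y_0$ is a hyperplane $D_0=\{z_\epsilon=0\}$, say with $\epsilon=(\tau,\{(s,a),(t,b)\})$.

At a general point of $D_0$, the only values in \eqref{values} that vanish are $f_s(a)$ and $f_t(b)$. Apply Lemma \ref{monodromy} to $f_s$ as a section of $\OO(nQ-a)$, with $\partial'=\partial\setminus\{a\}$. Do likewise for $f_t$, and apply the lemma as before to the other sections. We find that $D_0$ meets $Y_0'$. We also find, by the argument used for $W$, that for each $(j,l)\in J_s\times J_t$ the locus
$$x_j=a,\qquad x_l=b$$
above a dense open subset of $D_0$ is irreducible. These loci make up the whole preimage of that subset, so $D$ is the closure of one of them.

By completeness, some conjugation $c$ induces $\tau$ on $\partial$ and maps this $j$ to this $l$. It interchanges $(s,a)$ and $(t,b)$, so it fixes $\epsilon$. Hence its fixed points are dense in the hyperplane $D_0$. Above a general such point, number the zeros as in the first paragraph of this step, taking care that $x_j=a$. Then $x_l=c(a)=b$, so we obtain a $c$-fixed point of $D$. Since $D$ is irreducible and finite over $D_0$, these points are dense in $D$. This is hypothesis (2).
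\end{proof}

\section{Decidability}

We use two-sorted structures $(M,\VV)$, where $M$ is a field of characteristic zero and $\VV$ indexes a family of nontrivial valuations of $M$ through the relation $v(x)\ge0$. Let $\OO$ be the intersection of their valuation rings. An algebraic field $L$ is given all its nontrivial valuations, so that $\OO=\OO_L$. A tilde denotes algebraic closure.

The \emph{pattern} of a tuple $\bar x$ at $v$ is $\pi_v(\bar x)=\{\nu\colon v(x_\nu)<0\}$. Put $\Pi(\bar x)=\{\pi_v(\bar x)\colon v\in\VV\}$. Let $\Sigma$ be the theory of those structures $(M,\VV)$ which satisfy the following axioms.
\begin{enumerate}
\item[(S1)] $\emptyset\in\Pi(\bar x)$ for every $\bar x$.
\item[(S2)] If $\bar x$ is algebraic over $\Q$, then $\Pi(\bar x)$ is the set of patterns of $\bar x$ at the finite places of $\Q(\bar x)$.
\item[(S3)] Let $V$ be a geometrically irreducible affine variety over $M$, let $\bar\phi$ be a tuple of regular functions on $V$, and let $\Pi$ be a set of patterns with $\emptyset\in\Pi$. For $v\in\VV$ let $\Pi_v$ be the set of patterns of the tuples $\bar\phi(P)$, $P\in V(\widetilde M)$, at an extension of $v$ to $\widetilde M$. If every $\Pi_v$ meets $\Pi$, and $\Pi\subset\bigcup_v\Pi_v$, then $\Pi(\bar\phi(P))=\Pi$ for some $P\in V(M)$.
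\end{enumerate}
These are recursively enumerable first-order schemes. For (S3) this follows from the effective definability of geometric irreducibility, and from effective quantifier elimination for algebraically closed valued fields. Taking $\bar\phi$ empty shows that $M$ is PAC.

\begin{lemma}\label{axioms}
If $L\supset T$ satisfies Rumely's local-global principle, then $L$ is a model of $\Sigma$.
\end{lemma}
\begin{proof}
Only (S3) needs an argument. Let $V$ and $\bar\phi$ be defined over a number field $k\subset L$. Then $\Pi_v$ depends only on $v|_k$, and it contains $\emptyset$ for almost all places of $k$. Each finite place of $k$ has infinitely many extensions to $L$, since $L$ contains all real quadratic fields. After enlarging $k$, we can therefore assign to each finite place $v$ of $k$ a pattern in $\Pi\cap\Pi_v$, so that almost all places receive $\emptyset$ and every member of $\Pi$ is used. Requiring $\bar\phi$ to have the assigned patterns is a Skolem datum controlled by $\bar\phi$. Any solution in $V(L)$ will do.
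\end{proof}

Let $(M_1,\VV_1)$ and $(M_2,\VV_2)$ be $\aleph_1$-saturated models of $\Sigma$. Call an isomorphism $\sigma\colon F_1\to F_2$ between countable, relatively algebraically closed subfields \emph{good} if it is a partial elementary map between the pure fields $M_1$ and $M_2$, and $\Pi(\sigma\bar x)=\Pi(\bar x)$ for all tuples $\bar x$ from $F_1$.

\begin{lemma}\label{extend}
A good map $\sigma\colon F_1\to F_2$ extends to a good map on any countable, relatively algebraically closed subfield $F'\supset F_1$ of $M_1$. Given $b\in F'\setminus F_1$ and $b'\in M_2$, the extension can be chosen not to send $b$ to $b'$.
\end{lemma}
\begin{proof}
By saturation, $\sigma$ extends to an embedding of $F'$ in $M_2$ that is elementary for the pure fields. Use it to regard $F'$ as a subfield of $M_2$ containing $F=F_2$. Patterns of tuples from $F'$ will still be computed with the valuations coming from $\VV_1$.

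The group $G_{M_2}$ acts diagonally on the domain $\widetilde B=\widetilde{F'}\otimes_{\widetilde F}\widetilde M_2$. Let $B$ be the ring of invariants. By Galois descent, $\widetilde B=B\otimes_{M_2}\widetilde M_2$. So $B$ is a geometrically integral $M_2$-algebra of countable dimension, and it contains $F'\otimes_FM_2$.

An $M_2$-algebra homomorphism $\psi\colon B\to M_2$ induces an $\widetilde F$-embedding $\widetilde{F'}\to\widetilde M_2$ that commutes with $G_{M_2}$. By the elementary equivalence theorem for PAC fields \cite[Theorem 20.3.3]{FJ}, the restriction $x\mapsto\psi(x\otimes1)$ of such an embedding to $F'$ is elementary for the pure field $M_2$. In particular its image is relatively algebraically closed. So it suffices to find $\psi$ such that $\Pi(\psi(\bar x\otimes1))=\Pi(\bar x)$ for all $\bar x$ from $F'$, and $\psi(b\otimes1)\ne b'$.

By saturation, it is enough to do this for one tuple $\bar x$ and one finitely generated subalgebra $B_0\subset B$ containing $\bar x\otimes1$ and $b\otimes1$. The element $b\otimes1-1\otimes b'$ is nonzero. Let $V$ be the open subset of $\mathrm{Spec}\,B_0$ where it does not vanish. We apply (S3) to $V$, with $\bar\phi=\bar x\otimes1$ and $\Pi=\Pi(\bar x)$. By (S1), $\emptyset\in\Pi$.

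As $\sigma$ is good and the models are saturated, $\VV_1$ and $\VV_2$ induce the same set of valuation rings on $F$. Suppose that $v_1\in\VV_1$ and $v_2\in\VV_2$ agree on $F$. Then their restrictions to $F'$ and $M_2$ have a common extension to the fraction field of $F'\otimes_FM_2$. Indeed, the tensor product of the two valuation rings over that of $F$ embeds in this field, by flatness. It has a prime ideal above both maximal ideals, and we take a valuation ring dominating the localization there.

Extend this valuation to the fraction field of $\widetilde B$. The generic point of $V$ then has pattern $\pi_{v_1}(\bar x)$ in a valued field extending $(\widetilde M_2,v_2)$. By model completeness of algebraically closed valued fields, $\pi_{v_1}(\bar x)\in\Pi_{v_2}$. Every $v_2$ agrees on $F$ with some $v_1$, and conversely. So both hypotheses of (S3) hold.
\end{proof}

\begin{thm}\label{transfer}
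Let $L\supset T$ satisfy Rumely's local-global principle. Then $\Th(\OO_L)$ and $\Th(L)$ are Turing equivalent, and $\Z$ is not definable in $\OO_L$, even with parameters.
\end{thm}
\begin{proof}
By Lemma \ref{extend}, the good maps form a back-and-forth system. They preserve $\OO$, because $x\in\OO$ if and only if $\Pi(x)=\{\emptyset\}$. Hence they are elementary for the pairs $(M,\OO)$.

Take two $\aleph_1$-saturated models of $\Sigma\cup\Th(L)$. Their fields are elementarily equivalent, so there is an isomorphism between the algebraic parts that is elementary for the pure fields. It is good by (S2). Thus $\Sigma\cup\Th(L)$ decides every sentence about $\OO$, and by Lemma \ref{axioms} it decides it as $\OO_L$ does. A search for proofs now computes $\Th(\OO_L)$ from $\Th(L)$. Conversely, $L$ is interpretable in $\OO_L$.

Suppose that $\Z$ is definable in $\OO_L$. Then so is the function $n\mapsto2^n$ on $\N$. In an $\aleph_1$-saturated elementary extension $(M,\VV)$ of $L$, take a nonstandard natural number $t$. Let $b=2^t$, and let $F$ be the relative algebraic closure of $L(t)$ in $M$. A nonzero polynomial over $L$ vanishes at only finitely many pairs $(n,2^n)$, so $b\notin F$. By Lemma \ref{extend}, the identity of $F$ extends to a good map that moves $b$. This is absurd, as $b$ is definable over $F$.
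\end{proof}

We can now assemble the results.

\begin{mainthm}
If $L/L^+$ is not big, then $\Z$ is definable in $\OO_L$, uniformly and without parameters. If $L/\Q$ is Galois, contains $T$ and is big over $T$, then every algebraic extension $L'$ of $L$ satisfies Rumely's local-global principle, $\Z$ is not definable in $\OO_{L'}$, and $\Th(\OO_{L'})$ is Turing equivalent to $\Th(L')$.
\end{mainthm}
\begin{proof}
For the first assertion, relativize the formula of Lemma \ref{defZ} to the definable ring $R$, which is totally real by Lemma \ref{real}. For the second, $L$ is Galois over $\Q$ and not totally real, so it has no real embedding. Apply Theorems \ref{LGP} and \ref{transfer}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{examples}]
(i) The conjugations lie in the unique Sylow $2$-subgroup of $\Gal(\Q^{\rm nil}/\Q)$, so no odd prime divides $[\Q^{\rm nil}T:T]$. In the other two cases $[LT:T]$ is finite or divides $[K^{(d)}:\Q]$, which has only finitely many prime factors.

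(ii) The field $T(i)$ contains all roots of unity. It does not contain $2^{1/2p}$ for any prime $p$, because its real elements are totally real. By Kummer theory, $\Gal(L_\infty/T(i))\cong\widehat\Z$, and the subextension of degree $m$ is $T(i,2^{1/2m})$. So $L_\infty/T$ is big and no proper intermediate field is. Since $L_\infty/\Q$ is Galois, it remains to show that the field $L_\infty$ is decidable.

It is PAC, and it is Hilbertian by the theorems of Weissauer and Kuyk \cite{FJ}. Hence it is $\omega$-free \cite{FV}. The theory of an $\omega$-free PAC field of characteristic zero is axiomatized by a recursive set of sentences, together with the sentences saying which polynomials over $\Q$ have a root in it \cite[Chapter 27]{FJ}. Degrees of finite extensions of $T(i)$ can be computed from finite Galois groups over $\Q$ and their conjugations. Finally, an algebraic number $\alpha$ of degree $m$ over $T(i)$ lies in $L_\infty$ if and only if $T(i,\alpha,2^{1/2m})$ has degree $m$ over $T(i)$. So these sentences form a recursive set.
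\end{proof}

Two cases of Problem \ref{problem} remain beyond these arguments. One is that of big extensions of $T(i)$ that contain no big Galois extension of $T$, where Lemma \ref{complete} is unavailable. The other is that of fields, such as the maximal prosolvable extension $\Q^{\rm solv}$, that are big over their totally real subfield but do not contain $T$. Part (b) does show that $\Z$ is not definable in the ring of integers of $T\Q^{\rm solv}$.

\begin{thebibliography}{99}

\bibitem{Bo} S. Bosca, \emph{Principalization of ideals in abelian extensions of number fields}, with an appendix by G. Gras and J.-F. Jaulent, arXiv:0803.4147.

\bibitem{Da} L. Darni\`ere, \emph{Pseudo algebraically closed rings}, Manuscripta Math. 105 (2001), 13--46.

\bibitem{De} J. Denef, \emph{Diophantine sets over algebraic integer rings. II}, Trans. Amer. Math. Soc. 257 (1980), 227--236.

\bibitem{vdD} L. van den Dries, \emph{Elimination theory for the ring of algebraic integers}, J. Reine Angew. Math. 388 (1988), 189--205.

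\bibitem{FT} W. Feit and J. G. Thompson, \emph{Solvability of groups of odd order}, Pacific J. Math. 13 (1963), 775--1029.

\bibitem{FJ} M. Fried and M. Jarden, \emph{Field Arithmetic}, third edition, Springer, 2008.

\bibitem{FV} M. Fried and H. V\"olklein, \emph{The embedding problem over a Hilbertian PAC-field}, Ann. of Math. 135 (1992), 469--481.

\bibitem{Gl} G. Glauberman, \emph{Central elements in core-free groups}, J. Algebra 4 (1966), 403--420.

\bibitem{JR} M. Jarden and A. Razon, \emph{Rumely's local global principle for algebraic P$\mathcal S$C fields over rings}, Trans. Amer. Math. Soc. 350 (1998), 55--85.

\bibitem{Ja} J.-F. Jaulent, \emph{Abelian capitulation of ray class groups}, arXiv:1801.07173.

\bibitem{Ko} J. Koenigsmann, \emph{Undecidability in number theory}, Lecture Notes in Math. 2111, Springer, 2014, 159--195.

\bibitem{MUV} C. Mart\'inez-Ranero, J. Utreras and C. R. Videla, \emph{Undecidability of $\Q^{(2)}$}, Proc. Amer. Math. Soc. 148 (2020), 961--964.

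\bibitem{MRS1} B. Mazur, K. Rubin and A. Shlapentokh, \emph{Defining $\Z$ using unit groups}, arXiv:2303.02521.

\bibitem{MRS2} B. Mazur, K. Rubin and A. Shlapentokh, \emph{The first-order theory of the ring of integers of any abelian extension of $\Q$ is undecidable}, arXiv:2611.19103.

\bibitem{MB} L. Moret-Bailly, \emph{Groupes de Picard et probl\`emes de Skolem. II}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989), 181--194.

\bibitem{Po} F. Pop, \emph{Embedding problems over large fields}, Ann. of Math. 144 (1996), 1--34.

\bibitem{Ro} J. Robinson, \emph{On the decision problem for algebraic rings}, Studies in Mathematical Analysis and Related Topics, Stanford Univ. Press, 1962, 297--304.

\bibitem{Ru1} R. Rumely, \emph{Arithmetic over the ring of all algebraic integers}, J. Reine Angew. Math. 368 (1986), 127--133.

\bibitem{Ru2} R. Rumely, \emph{Capacity Theory with Local Rationality: The Strong Fekete--Szeg\H{o} Theorem on Curves}, Math. Surveys Monogr. 193, Amer. Math. Soc., 2013.

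\bibitem{Sh} A. Shlapentokh, \emph{First order decidability and definability of integers in infinite algebraic extensions of rational numbers}, arXiv:1307.0743.

\bibitem{Sp1} C. Springer, \emph{Definability and decidability for rings of integers in totally imaginary fields}, arXiv:2207.00140.

\bibitem{Sp2} C. Springer, \emph{Definability and undecidability via the torsion subgroup of units}, arXiv:2609.27210.

\end{thebibliography}

\end{document}
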